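\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,paralist,color}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\newcommand\Defn[1]{\textbf{\color{blue}#1}}
\newcommand\Claim[1]{\smallskip\noindent\textbf{Claim #1:}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\herdisc}{herdisc}

\title[Linearly many derived subdivisions]{Linearly many derived subdivisions make every $3$-sphere polytopal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{PL sphere; polytopality; derived subdivision; normal surface}

\begin{document}

\begin{abstract}
We show that the number of derived subdivisions needed to make a sphere with $n$ facets polytopal is, in the worst case, $\Theta(n)$ for $3$-spheres and $\Theta(\log n)$ for star-shaped spheres of any fixed dimension $d\ge3$. The proof also lowers the King--Mijatovi\'c bound on Pachner moves for the $3$-sphere from $2^{O(n^2)}$ to $2^{O(n)}$.
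\end{abstract}

\maketitle

\subsection{Making a PL sphere polytopal in few steps}
To form a \Defn{derived subdivision} $\sd\Delta$ of a simplicial complex $\Delta$, pick a point $v_F$ in the relative interior of each nonempty face $F$, and span a simplex on $v_{F_0},\dots,v_{F_t}$ for each chain $F_0\subset\dots\subset F_t$. We write $\sd^k\Delta$ for the result of $k$ such rounds. The points may be picked freely in every round, without affecting the combinatorial type. For a PL sphere $\Delta$, let $k(\Delta)$ be the least $k$ for which $\sd^k\Delta$ is \Defn{polytopal}, that is, isomorphic to the boundary complex of a convex polytope. We call $\Delta$ \Defn{star-shaped} if it is isomorphic to a complete simplicial fan.

The \Defn{size} $|f|$ of a PL homeomorphism $f\colon K\to L$ between polytopal complexes is the least number of simplices that cover $K$, each lying in a face of $K$ and mapped affinely into a face of $L$. For a PL $d$-sphere $\Delta$, let $N(\Delta)$ be the least size of a PL homeomorphism from $\Delta$ to the boundary of the simplex $\sigma^{d+1}$.

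Logarithms are binary. The letters $c$ and $C$ denote positive constants that depend at most on the dimension and may change from line to line. Adiprasito and Izmestiev \cite{AI} proved that $k(\Delta)$ is always finite. We sharpen their theorem as follows.

\begin{thm}\label{thm:main}
Let $\Delta$ be a PL $d$-sphere with $n$ facets, $d\ge3$.
\begin{compactenum}[\rm (a)]
\item We have $c\log N(\Delta)-\log n\le k(\Delta)\le C\log N(\Delta)$.
\item If $d=3$, then $N(\Delta)\le2^{Cn}$ and $k(\Delta)\le Cn$. For all large $n$, some $3$-sphere with at most $n$ facets has $k\ge cn$.
\item If $\Delta$ is star-shaped, or if $d=3$ and $\Delta$ is shellable, then $k(\Delta)\le C\log n$. For every $d\ge3$ and all large $n$, some $d$-sphere with at most $n$ facets is both star-shaped and shellable and has $k\ge c\log n$.
\end{compactenum}
\end{thm}

The bound for $d=3$ in \cite{AI} is triply exponential in $n^2$; for $d\ge5$ it is shown there that no computable bound exists. The former comes from the work of King \cite{King01,King04} and Mijatovi\'c \cite{Mij}, which rests on a system of normal spheres with $2^{O(n^2)}$ discs. To our knowledge their estimates have not been improved, cf.\ \cite[Thm.~3.3]{Lac}; Mijatovi\'c singled out this system as the only source of the square in his exponent. The lower bound in (b) is essentially due to King \cite{King04}, building on \cite{HST}, and we include a short proof. Part (c) contrasts with the theorem of Adiprasito and Benedetti \cite[Thm.~A]{AB} that two derived subdivisions make any triangulation of a convex polytope shellable. The related problem of counting rays in \emph{smooth} projective refinements of fans is studied in \cite{Bak}.

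For links formed by edges of $\Delta$, King bounded the bridge number by $2^{O(n^2)}$ and showed that it can be exponential \cite{King01,King04}. Part (b) closes this gap.

\begin{cor}
A link formed by edges of a $3$-sphere with $n$ facets has crossing number, and hence bridge number, at most $2^{Cn}$.
\end{cor}
\begin{proof}
In a Schlegel diagram of $\sd^{k(\Delta)}\Delta$, the link consists of at most $2n\cdot2^{k(\Delta)}$ straight segments. In a generic projection, any two of them cross at most once.
\end{proof}

We collect some rules for sizes. When the complexes at hand have at most $m$ faces, call a homeomorphism \Defn{small} if its size is at most $m^C$. Call a ball or sphere \Defn{standard} if a small homeomorphism takes it to a simplex or to the boundary of one.
\begin{compactenum}[\rm (S1)]
\item Size is subadditive under gluing. It grows by at most a constant factor under inversion, coning, restriction to a subcomplex, and product with an interval. Moreover $|g\circ f|\le C|f||g|$, as the intersection of two simplices can be cut into $C$ simplices.
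\item The identity between a complex and a subdivision of it is small. So is the map between combinatorially equivalent complexes that is simplicial on their barycentric subdivisions.
\item The boundary of a convex polytope is standard: overlay its fan with that of a simplex and use (S2). Hence convex polytopes, and cones over standard spheres, are standard. By Steinitz's theorem \cite{Z}, so are all $2$-spheres and $2$-discs. (Triangulate the disc, cone off its boundary, realize the result as a $3$-polytope, and project from the apex onto a convex polygon.)
\item A small homeomorphism between the boundaries of two standard balls extends to a small homeomorphism of the balls, by coning.
\end{compactenum}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(a)}]
If $\sd^k\Delta$ is polytopal, then $N(\Delta)\le(C^kn)^C$ by (S2) and (S3). This is the lower bound.

For the upper bound we follow the plan of \cite{AI}, but replace the refinement lemma used there with a binary search in a cylindrical decomposition, cf.\ \cite{Col}. Say that a function \Defn{crosses} a face if it takes both a positive and a negative value on it.

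\begin{lem}\label{lem:cut}
Let $K$ be a simplicial complex, let $p\colon K\to\R^j$ be affine on every face, and let $\ell_1,\dots,\ell_m$ be affine functions on $\R^j$. There is a derived subdivision $\sd^kK$ with $k\le(2^j-1)\log(2m)$ in which no face is crossed by any $\ell_i\circ p$.
\end{lem}
\begin{proof}
We use induction on $j$. Constant functions cross nothing. This settles $j=0$, and otherwise lets us assume, after choosing generic coordinates and rescaling, that $\ell_i=x_j-g_i(x_1,\dots,x_{j-1})$.

Apply the induction hypothesis to the at most $m^2/2$ differences $g_a-g_b$. After at most $(2^j-2)\log(2m)$ rounds, the functions $\ell_i\circ p$ are totally ordered on each face. Let $u_i(x)$ be the $i$-th largest of the numbers $\ell_1(p(x)),\dots,\ell_m(p(x))$. On each face, $u_1\ge\dots\ge u_m$ are the functions $\ell_i\circ p$ in some order, so it suffices to remove the crossings by the $u_i$.

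We spend one round on each $s=\lfloor\log m\rfloor,\dots,1,0$. Suppose that the $u_i$ with $2^{s+1}\mid i$ cross no face, which is vacuous at the start. Then a face $F$ is crossed by at most one $u_i$ with $2^s\mid i$: if two functions cross $F$, so do all functions between them. If there is such a $u_i$, choose $v_F$ with $u_i(v_F)=0$; otherwise choose $v_F$ arbitrarily.

Now fix $i$ with $2^s\mid i$ and a chain $F_0\subset\dots\subset F_t$. The faces crossed by $u_i$ form a final segment of the chain, and $u_i$ vanishes at their new vertices. The other vertices of the corresponding simplex lie in a single face not crossed by $u_i$. So $u_i$ does not cross this simplex.
\end{proof}

\Claim{1} Some $\sd^a\Delta$ with $a\le C\log N(\Delta)$ is star-shaped.

Let $f\colon\Delta\to\partial\sigma^{d+1}$ have size $N=N(\Delta)$, with covering $d$-simplices $s_1,\dots,s_N$. Placing the vertices of $\Delta$ generically gives a map $p\colon\Delta\to\R^d$ that is affine and injective on each face. Apply Lemma \ref{lem:cut} to the $(d+1)N$ functions that define the facets of the simplices $p(s_i)$.

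Let $G$ be a facet of the resulting complex $\sd^a\Delta$, and let $s_i$ contain an interior point of $G$. None of the functions crosses $G$, so $p(G)\subset p(s_i)$. Since $G$ and $s_i$ lie in the same facet of $\Delta$, we get $G\subset s_i$. Thus $f(\sd^a\Delta)$ is a subdivision of $\partial\sigma^{d+1}$, and the cones over its faces form a complete fan.

\smallskip
A complete fan, or a triangulation of a convex polytope, is \Defn{regular} if some function is affine on all its faces and strictly convex across all its walls (interior faces of codimension one). A regular fan is the fan over the faces of a polytope.

\Claim{2} A complete simplicial fan $\mathcal F$ with $m$ facets has a regular derived subdivision $\sd^b\mathcal F$ with $b\le C\log m$.

Let $\ell_i$ be linear forms defining the hyperplanes spanned by the walls of $\mathcal F$. By Lemma \ref{lem:cut}, the convex function $\varphi=\sum|\ell_i|$ is linear on the cones of some $\sd^b\mathcal F$ with $b\le C\log m$. It is strictly convex across every wall that lies in a wall of $\mathcal F$.

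The other walls are handled as in \cite{AI}. Write $\sd^b\mathcal F$ as the result of a sequence of stellar subdivisions. Let $h_i$ be linear on the cones present after step $i$, equal to $-1$ at the new vertex and to $0$ at all others. It is strictly convex across the walls that step $i$ creates inside the previous facets, and the earlier functions $h_{i'}$ are linear there. Hence $\varphi+\sum\varepsilon_ih_i$, with $1\gg\varepsilon_1\gg\varepsilon_2\gg\dots>0$, is strictly convex across all walls.

\smallskip
Since $n\le N$, the fan of Claim 1 has $((d+1)!)^an\le N^C$ facets. Therefore $k(\Delta)\le a+b\le C\log N$.
\end{proof}

Claim 2 also proves the upper bound for star-shaped spheres in Theorem \ref{thm:main}(c).

\subsection{Collapsible $3$-spheres}
Removing the last facet of a shelling leaves a collapsible ball. So the upper bound for shellable $3$-spheres follows from part (a) and the next proposition, which we will also need for part (b).

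\begin{prp}\label{prp:sweep}
Let $X$ be a regular CW decomposition of $S^3$ with $m$ cells that becomes collapsible when one $3$-cell is removed. Then its barycentric subdivision $K$ satisfies $N(K)\le m^C$.
\end{prp}

\begin{proof}
Reverse the collapse, so that $X$ is built from a vertex by adding pairs $(e,f)$, with $e$ a free face of $f$, and finally one $3$-cell. List the corresponding vertices $v_0,\dots,v_r$ of $K$ in this order, with $f$ just before $e$. Let $h$ be affine on the faces of $K$, with $h(v_i)=i$.

The \emph{lower link} of a vertex is the subcomplex of its link induced by the earlier vertices. For $f$ it is $\partial f$ minus the open cell $e$, and for $e$ it is a cone with apex $f$. So it is contractible for all vertices other than $v_0$ and $v_r$. Put
\[L_i=h^{-1}(i-\tfrac12),\qquad Z_i=h^{-1}[i-\tfrac12,i+\tfrac12],\]
with the polytopal structures cut out by $K$. Write $\sigma=\sigma^3$.

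\Claim{1} For $0<i<r$ there is a small homeomorphism $g_i\colon Z_i\to\partial\sigma\times[i,i+1]$ that takes $L_i$ to the bottom and $L_{i+1}$ to the top.

Let $v=v_i$, and let $D$, $D'$ and $Q$ be the intersections of $\St v$ with $L_i$, $L_{i+1}$ and $Z_i$. Projection from $v$ identifies $D$ with $\Lk v\cap\{h\le i-\frac12\}$. This is a regular neighborhood of the lower link in the $2$-sphere $\Lk v$, hence a disc. Likewise $D'$ is identified with the closed complement of the disc $\Lk v\cap\{h\le i+\frac12\}$, so it is a disc too.

Let $K-v$ consist of the faces not containing $v$. It has no vertex in $Z_i$, so $(K-v)\cap Z_i$ is combinatorially equivalent to $((K-v)\cap L_i)\times[0,1]$. Extend the resulting small homeomorphism by the identity on $D$. Using (S4), extend it first to $D'\to D\times\{1\}$ and then to $Q\to D\times[0,1]$. The last step is allowed because $Q$ is a cone with apex $v$ over the $2$-sphere $D\cup(\Lk v\cap Z_i)\cup D'$.

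We obtain a small homeomorphism $Z_i\to L_i\times[0,1]$. As $L_1\cong\Lk v_0$, all $L_i$ are $2$-spheres, and (S3) gives the claim.

\smallskip
The maps $g_i$ need not agree on the spheres $L_i$. The following form of Alexander's trick lets us correct them without the sizes piling up.

\Claim{2} Every PL homeomorphism $\varphi$ of $\partial\sigma\times\{0\}$ extends to a homeomorphism of $\partial\sigma\times[0,1]$ of size at most $C|\varphi|$ whose restriction to $\partial\sigma\times\{1\}$ has size at most $C$.

Let $\tau$ be any tetrahedron in the interior of $\sigma$. Overlay the fans over the faces of $\sigma$ and $\tau$, with a common apex inside $\tau$. This cuts the shell between $\partial\sigma$ and $\partial\tau$ into at most $C$ truncated cones, each combinatorially a prism over its outer face. So there is a homeomorphism $j_\tau$ of size at most $C$ from $\partial\sigma\times[0,1]$ onto the shell, which is the identity on $\partial\sigma\times\{0\}$.

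Let $\hat\varphi\colon\sigma\to\sigma$ be the cone over $\varphi$, and choose $\tau$ so that $\hat\varphi$ is affine on it. Then $j_{\hat\varphi(\tau)}^{-1}\circ\hat\varphi\circ j_\tau$ is the required extension.

\smallskip
Put $\Phi_1=\mathrm{id}$. For $i>1$, let $\Phi_i$ be the extension to $\partial\sigma\times[i,i+1]$, given by Claim 2, of the homeomorphism $\Phi_{i-1}g_{i-1}g_i^{-1}$ of $\partial\sigma\times\{i\}$. There $\Phi_{i-1}$ has size at most $C$, so all $\Phi_i$ are small, uniformly in $i$. The maps $\Phi_ig_i$ fit together. The rest of $K$ consists of cones over $L_1$ and $L_r$, which we map to $\sigma\times\{1\}$ and $\sigma\times\{r\}$ by (S4). This gives a small homeomorphism from $K$ to the boundary of the polytope $\sigma\times[1,r]$.
\end{proof}

\subsection{Arbitrary $3$-spheres}
Fix a simplicial $3$-sphere $\Delta$ with $n$ tetrahedra. A closed surface in $\Delta$ is \Defn{normal} if it meets each tetrahedron in disjoint triangles and quadrilaterals, which separate one or two vertices, respectively, from the others. It is \Defn{almost normal} if, besides such discs, it contains exactly one \Defn{octagon}, a disc that meets two opposite edges twice and the other four once.

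Let $\Sigma$ be a union of disjoint normal spheres that includes a small sphere around each vertex. It cuts $S^3$ into \Defn{chambers} and the edges of $\Delta$ into \Defn{segments}. It cuts each triangle into three corner triangles, some rectangles and one hexagon. It cuts each tetrahedron into \Defn{blocks} of the following kinds:
\begin{compactitem}
\item four \emph{corners}, each containing a vertex;
\item \emph{slabs}, lying between two discs of the same type;
\item either one \emph{core}, bounded by four triangles of $\Sigma$, or two \emph{prisms}, each bounded by two triangles and a quadrilateral of $\Sigma$.
\end{compactitem}
The discs of $\Sigma$ that bound a block are its \Defn{caps}. An octagon disjoint from $\Sigma$ lies in a core, since no other block meets all six edges.

We require that no two spheres of $\Sigma$ are parallel; equivalently, no chamber consists of slabs only. Then there are at most $6n$ chambers. Each vertex lies in a chamber made of corners, and we call the other chambers \Defn{inner}. A normal sphere $G$ in an inner chamber $R$ is \Defn{new} if it is not parallel to a component of $\partial R$. In this case $\Sigma\cup G$ meets our requirements again.

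\begin{lem}[Rubinstein, Thompson {\cite[Lem.~4]{Tho}}; see also {\cite[Sec.~2]{Mij}}]\label{lem:RT}
An inner chamber that has connected boundary and contains no new sphere contains an almost normal sphere.
\end{lem}

The references state this for a maximal system $\Sigma$ and a chamber that is a ball. Our chamber is a ball by Alexander's theorem, and it is unchanged when $\Sigma$ is enlarged to a maximal system.

As in \cite{King01,Mij}, we build $\Sigma$ one sphere at a time. In those papers each sphere multiplies the number of discs by $2^{O(n)}$. We will instead charge each sphere to the cores that it destroys. This accounting is suggested by Tollefson's quadrilateral coordinates \cite{Tol} and by the crushing procedure of Jaco and Rubinstein \cite{JR}. We also use the determinant estimate for vertex solutions, cf.\ \cite{HLP}, and Casson's device of subtracting the number of octagons from the Euler characteristic.

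\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(b), upper bounds}]
For a surface $G$ disjoint from $\Sigma$, let $\mu(G)$ be the largest number of points in which $G$ meets a segment. Let $s(G)$ be the number of cores in which $G$ has a quadrilateral or an octagon.

\Claim{1} Let $R$ be an inner chamber with connected boundary $S$. If $R$ contains a new sphere, then it contains one with $\mu(G)+1\le5\cdot4^{s(G)}$. Otherwise it contains an almost normal sphere with $\mu(G)\le8\cdot4^n$.

Let $\Gamma\subset S$ be the graph whose nodes are the caps of the prisms and cores of $R$, two caps being joined if they share a side of a hexagon. The slabs of $R$, together with thin neighborhoods of its rectangles and segments, form an interval bundle $B$ over a compact surface. The segments are fibres, and $B\cap S$ is the complement of an open regular neighborhood of $\Gamma$. The frontier of $B$ in $R$ is two-sided, so it consists of vertical annuli. Every component of $B$ has nonempty frontier, since $R$ does not consist of slabs only.

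\emph{Suppose first that $\Gamma$ is disconnected.} Then some boundary curve $\gamma^+$ of $B\cap S$ has nodes of $\Gamma$ on both sides. Let $A$ be the vertical annulus containing $\gamma^+$, and let $\gamma^-$ be its other boundary curve. Push $A$ slightly into $B$. The curves $\gamma^\pm$ cut $S$ into two discs $D^\pm$ and an annulus $E$. As $A$ separates the ball $R$, the annulus $E$ lies on one side of $A$ and both discs lie on the other.

Push the disc $E\cup D^-$ slightly into $R$, and push a second copy of $D^-$ slightly further. Join their boundaries by an annulus that runs along $A$, tilted so as to be transverse to the fibres. The resulting sphere $G$ is transverse to the fibres inside $B$ and parallel to $S$ outside $B$. It is therefore normal, and $\mu(G)\le4$. It has no sheet along $D^+$, which contains a node of $\Gamma$, so it is new. This proves the claim in this case.

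\emph{Now suppose that $\Gamma$ is connected.} Let $F$ be a new sphere in $R$ if there is one, and an almost normal sphere from Lemma \ref{lem:RT} otherwise. For each node $D$ of $\Gamma$, take a variable $t_D$ that counts the discs parallel to $D$ in its block. For each core $P$ in which $F$ has quadrilaterals or an octagon, take a variable $q_P$ that counts the discs of that type.

Each edge $DD'$ of $\Gamma$ corresponds to a side of a hexagon. Counting the arcs parallel to this side from the two adjacent blocks gives an equation
\[t_D-t_{D'}+(\text{terms }\pm q_P)=0 .\]
Write this system as $Mx=0$. The $t$-columns of $M$ form the incidence matrix of an orientation of $\Gamma$, which is totally unimodular. A $q$-column has $\ell^1$-norm $4$ for a quadrilateral and $8$ for the octagon.

Every nonnegative integer solution $x$ describes a unique closed surface in $R$, up to isotopy preserving the blocks. Indeed, the prescribed discs match along the hexagons, and form a surface outside $B$ that meets the vertical annuli in parallel circles. Since $\Gamma$ is connected, the components of $B\cap S$ are discs, so each component of $B$ is a disc times an interval. Hence the circles can be filled in uniquely by horizontal discs. \emph{No further equations are needed.}

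Each segment can be slid through $B$ to a side of a hexagon. So the surface meets it in $t_D+t_{D'}+\epsilon q_P$ points for suitable $D$, $D'$, $P$ and $\epsilon\in\{0,1,2\}$, where $\epsilon=2$ occurs only for the octagon. It follows that the numbers of vertices, arcs and discs of the surface are linear in $x$. Thus so is $\chi-o$, where $\chi$ is the Euler characteristic and $o$ the number of octagons.

The solution with all $t_D=1$ and all $q_P=0$ describes a sphere parallel to $S$. This sphere would be a component of $F$ if all $t_D(F)$ were positive. So $t_{D_0}(F)=0$ for some node $D_0$. Consider the cone
\[\{x\ge0:\ Mx=0,\ t_{D_0}=0\}.\]
The function $\chi-o$ is positive at $F$, hence on some extreme ray. Let $s$ be the number of $q$-variables that are nonzero on this ray.

By Cramer's rule, the ray contains a nonzero integer vector $x$ whose nonzero entries are, up to sign, minors of $M$ that use only columns in the support of $x$. In such a minor, write each $q$-column as a sum of $4$ (or $8$) signed unit vectors and expand. Every resulting determinant is $0$ or $\pm1$, by total unimodularity. So the entries of $x$ are at most $4^s$, or at most $2\cdot4^s$ if the octagon occurs.

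The surface described by $x$ has a component $G$ with $\chi(G)>o(G)$. Being orientable, $G$ is a sphere with at most one octagon. Its vector lies on the same extreme ray, so $s(G)=s$. It is not parallel to $S$, because $t_{D_0}(G)=0$. If $F$ is normal, then $G$ is a new sphere with $\mu(G)\le3\cdot4^s$. Otherwise $R$ contains no new sphere, so $G$ is almost normal, and $\mu(G)\le8\cdot4^s$. This proves Claim 1.

\smallskip
Assume now that no inner chamber with connected boundary contains a new sphere. In each of these chambers choose an almost normal sphere as in Claim 1, and let $\Sigma^+$ be the union of $\Sigma$ with these spheres. We define a regular CW complex $X$ by cutting $\Delta$ along $\Sigma^+$, with one modification.

Each octagon $O$ cuts off a \emph{middle segment} from both edges that it meets twice. The ends of such a segment are opposite vertices of $O$. Draw the two corresponding diagonals of $O$, which cross at a new vertex. Insert two triangular $2$-cells, the \emph{fins}, on opposite sides of $O$, each bounded by a middle segment and its diagonal.

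The four triangles of $\Sigma^+$ nearest to $O$ bound a truncated tetrahedron, which $O$ and the fins cut into four $3$-cells. Each of these lies between one of the triangles and a disc made of a fin and half of $O$. These two discs are joined by three segments and three $2$-cells. We treat the four cells as slabs, with these discs as caps.

\Claim{2} Either there is a new sphere with $\mu\le2$, or $X$ becomes collapsible when one $3$-cell is removed.

Choose a spanning tree in the graph of each component of $\Sigma^+$, and extend their union to a spanning tree of the graph of $X$. Mark the edges of this tree. Whenever a $2$-cell has exactly one unmarked edge, mark that edge too, and continue for as long as possible. Let $Y$ consist of the tree together with the edges and $2$-cells used. It is collapsible by construction.

All edges in $\Sigma^+$ get marked, since in a $2$-sphere the edges outside a spanning tree are dual to a tree. The fins then mark the middle segments. At each vertex of $\Delta$ some segment belongs to the tree, and the corner triangles mark all the others.

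\emph{Suppose that all edges get marked.} Join two $3$-cells whenever they share a $2$-cell outside $Y$. This graph is connected, because $S^3\setminus Y$ is connected by Alexander duality. It is a tree, because $\chi(X)=0$ and $\chi(Y)=1$. After one $3$-cell is removed, $X$ collapses along this tree onto $Y$, and then to a point.

\emph{Suppose that some edge stays unmarked.} Let $Z$ consist of all cells of $X$ that have no unmarked edge. It contains $Y$ and has the same graph, so it is connected and simply connected. The boundary of a thin regular neighborhood of $Z$ is therefore a nonempty union of spheres. It meets each unmarked segment twice and misses the marked ones.

We check that this boundary is normal. The corners lie in $Z$. In any other block, call two caps equivalent if they are equal or joined by a marked segment. No rectangle or hexagon has exactly one unmarked side. Hence this is an equivalence relation, and every segment between equivalent caps is marked. If there is only one class, the block lies in $Z$. Otherwise each class spans a contractible piece of $Z$ in the boundary of the block, and contributes a single disc. In a core, this disc separates the vertices belonging to the class from the other vertices. In a prism or slab, it is parallel to a triangle or quadrilateral cap. In all cases it is a normal disc.

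Let $G$ be one of these normal spheres, and let $R$ be the chamber of $\Sigma$ containing it. As $Z\supset\Sigma^+$ is connected, all of $\Sigma^+$ lies on one side of $G$. Suppose that $G$ is parallel to a component $S$ of $\partial R$. Then $G$ separates $S$ from any other component, so $\partial R=S$, and $R$ contains an almost normal sphere of $\Sigma^+$. Its octagon cannot lie in the slabs between $S$ and $G$. So $G$ separates this sphere from $S$, a contradiction.

Thus $G$ is new, and by assumption $\partial R$ is disconnected. The segments of $X$ in $R$ are then those of $\Sigma$, so $\mu(G)\le2$.

\Claim{3} We can choose $\Sigma$ so that $X$ has at most $2^{Cn}$ cells and becomes collapsible when one $3$-cell is removed.

Start with the spheres around the vertices. There are three segments on each edge, and $n$ cores. As long as Claim 1 or Claim 2 supplies a new sphere $G$, add it to $\Sigma$. Each step increases the number of chambers, so there are at most $6n$ steps. A step multiplies the largest number of segments on an edge by at most $\mu(G)+1\le5\cdot4^{s(G)}$, and it lowers the number of cores by $s(G)$. So at the end each edge has at most
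\[3\cdot5^{6n}\cdot4^n\]
segments. The almost normal spheres lie in different chambers, so together they cost one more factor of at most $8\cdot4^n+1$. The process has stopped, so the second alternative of Claim 2 holds.

\Claim{4} There is a homeomorphism $\sd X\to\Delta$ of size at most $2^{Cn}$.

We show that the part of $\sd X$ in each face of $\Delta$ is a standard ball. The claim then follows by applying (S4) in turn to the edges, triangles and tetrahedra of $\Delta$. For edges and triangles, use (S3).

In a tetrahedron without an octagon, $X$ is combinatorially equivalent to a subdivision by disjoint planes. In barycentric coordinates, take planes $x_i=\mathrm{const}>\frac23$ for the triangles and $x_i+x_j=\mathrm{const}\in(\frac13,\frac23)$ for the quadrilaterals. So (S2) applies. In a tetrahedron with an octagon, the same holds outside the truncated tetrahedron around the octagon. Inside it, $X$ has one fixed combinatorial type, and we use one fixed PL homeomorphism that extends the barycentric maps on the four triangles.

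\smallskip
Claims 3 and 4 and Proposition \ref{prp:sweep} give $N(\Delta)\le2^{Cn}$. By part (a), $k(\Delta)\le Cn$.
\end{proof}

\subsection{Lower bounds from linking numbers}
A Schlegel diagram of a polytopal $3$-sphere is a regular triangulation of a tetrahedron \cite[Lect.~5]{Z}. It contains all edge cycles of the sphere, with the same linking numbers up to a common sign.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(b), lower bound}]
Triangulate $S^3$ as a union of solid tori $V$ and $V'$ with common boundary $U$. Arrange that a core curve $\alpha$ in the interior of $V$ and a meridian $\beta\subset U$ of $V$ are edge cycles. Let $\psi$ be a PL homeomorphism of $U$ that acts on homology by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, in the basis given by meridian and longitude.

Fix a triangulation of $U\times[0,1]$ whose ends are induced subcomplexes carrying the triangulations $U$ and $\psi(U)$. Stacking its images under $\psi^i\times\mathrm{id}$, for $0\le i<j$, gives a triangulation of $U\times[0,j]$ with ends $U$ and $\psi^j(U)$. Insert this complex and its mirror image between $V$ and $V'$.

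We obtain a $3$-sphere with at most $Cj$ facets in which $\alpha$ and $\psi^j(\beta)$ are cycles of bounded length, with $|\lk(\alpha,\psi^j(\beta))|\ge2^j$. If the $k$-th derived subdivision is polytopal, these cycles become polygons in $\R^3$ with at most $C2^k$ edges each. Hence $2^j\le C4^k$.
\end{proof}

For star-shaped spheres we use a whole matrix of linking numbers. The \Defn{discrepancy} of a matrix $\Lambda$ is the minimum of $\|\Lambda x\|_\infty$ over all vectors $x$ with entries $\pm1$. We write $\herdisc\Lambda$ for the largest discrepancy of a matrix formed by columns of $\Lambda$.

Let $\gamma_2(\Lambda)$ be the minimum of $\max_j\|u_j\|_2\cdot\max_i\|w_i\|_2$ over all factorizations $\Lambda_{ji}=\langle u_j,w_i\rangle$. This is a norm. It is submultiplicative under entrywise products, and unchanged when columns are repeated or when signs of rows or columns are switched. We need three known results.
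\begin{compactenum}[\rm (D1)]
\item If $\Lambda$ has $m\ge2$ rows, then $\gamma_2(\Lambda)/(C\log m)\le\herdisc\Lambda\le C\sqrt{\log m}\,\gamma_2(\Lambda)$ \cite{MNT}.
\item The incidence matrix of any halfplanes (rows) with $r$ points in $\R^2$ (columns) has discrepancy at most $Cr^{1/4}$ \cite{Mat}.
\item For every $r$ there are $r$ points in $\R^3$ whose incidence matrix with all halfspaces has discrepancy at least $cr^{1/3}$ \cite{Ale,CMS}.
\end{compactenum}

\begin{lem}\label{lem:link}
Let $\alpha_1,\dots,\alpha_r$ and $\beta_1,\dots,\beta_m$, $m\ge2$, be disjoint oriented cycles, with $\lambda$ edges each, in a regular triangulation of a convex $3$-polytope. Then the matrix $\Lambda_{ji}=\lk(\alpha_i,\beta_j)$ satisfies
\[\gamma_2(\Lambda)\le C\lambda^2r^{1/4}(\log m)^4.\]
\end{lem}

\begin{proof}
Choose generic coordinates $x,y,z$ and project to the $xy$-plane. Let $f$ be a convex function certifying regularity. For each edge $e$, choose an affine function $\ell_e\le f$ that agrees with $f$ exactly on $e$, and let $s(e)$ be its coefficient of $z$. Suppose that $e$ and $e'$ are disjoint, and that $p\in e$ lies vertically over $p'\in e'$. Then
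\[\ell_e(p)-\ell_e(p')>f(p)-f(p')>\ell_{e'}(p)-\ell_{e'}(p'),\]
so $s(e)>s(e')$. (This is the argument behind Edelsbrunner's acyclicity theorem \cite{Ede}.) Therefore, up to a common sign,
\[\lk(\alpha_i,\beta_j)=\sum_{e\subset\alpha_i,\ e'\subset\beta_j}\epsilon(e)\,\epsilon(e')\,\mathrm{cr}(e,e')\,\mathbf 1[s(e)>s(e')].\]
Here $\mathrm{cr}(e,e')\in\{0,\pm1\}$ is the signed crossing number of the projected edges, both directed by increasing $x$. The sign $\epsilon$ records whether this direction agrees with that of the cycle.

Let $I^+(p,e)$ be $1$ if the $x$-coordinate of $p$ lies strictly between those of the ends of $e$ and the projection of $p$ is above that of $e$. Otherwise let it be $0$. Define $I^-(p,e)$ in the same way with ``below''. Write $e=ab$ and $e'=a'b'$ in order of increasing $x$. Comparing the two edges at both ends of their common $x$-range gives
\[\mathrm{cr}(e,e')=I^+(b',e)-I^+(a',e)+I^-(b,e')-I^-(a,e').\]

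Number the edges of each cycle from $1$ to $\lambda$. The two formulas write $\Lambda$ as a sum of $4\lambda^2$ matrices. Up to signs of rows and columns, each of these is the entrywise product of four $0/1$ matrices.

Three of the factors compare a number attached to the row with a number attached to the column. Such a matrix has $\herdisc\le1$, as one sees by sorting the columns and alternating signs. So its $\gamma_2$-norm is at most $C\log m$ by (D1). The fourth factor tests whether a point is above, or below, a line. After point--line duality, if necessary, its columns are $r$ points and its rows are halfplanes. Its $\gamma_2$-norm is at most $Cr^{1/4}\log m$ by (D1) and (D2).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}(c), lower bound}]
Take $r$ points $a=(a_1,a_2,a_3)$ as in (D3). The points in an upper halfspace are those not in the opposite lower halfspace, and some lower halfspace contains all points. So lower halfspaces alone give discrepancy at least $cr^{1/3}$, with a smaller $c$.

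These halfspaces cut out $m\le Cr^3$ different subsets. For each subset choose a halfspace $z<b_2x-b_1y+b_3$ whose boundary misses the points, and let $\Lambda$ be the resulting incidence matrix. After a perturbation, the numbers $a_1$ are distinct, and so are the numbers $b_1$.

\Claim{1} $\Lambda$ is the matrix of linking numbers of $r+m$ disjoint triangles in $\R^3$.

Let $\alpha_a$ be the boundary of a triangle in the plane $y=a_1$, whose base is a long segment of the line $z=a_2x+a_3$ and whose apex is far above. Let $\beta_b$ be the boundary of a triangle in the plane $x=b_1$, whose base is a long segment of the line $z=b_2y+b_3$ and whose apex is far below.

The cycle $\alpha_a$ pierces the triangle bounded by $\beta_b$ once if its base passes under the base of $\beta_b$, and misses it otherwise. The first case occurs exactly when $a_2b_1+a_3<b_2a_1+b_3$, that is, when $a$ lies in the halfspace given by $b$. Orienting the cycles of each family alike gives the claim.

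\Claim{2} Some triangulation $T$ of a tetrahedron, with at most $r^C$ facets, contains all these cycles with their edges unsubdivided.

Surround each edge $e$ by a thin triangular bipyramid with axis $e$, so that different bipyramids meet only in common ends of their axes. Cut a large tetrahedron by the facet planes of all bipyramids, subdivide barycentrically, and remove the interiors of the bipyramids.

Each bipyramid is the union of three tetrahedra around $e$, separated by three triangles. Fill in first these triangles and then these tetrahedra, by coning their subdivided boundaries from an interior point. This leaves $e$ intact.

\smallskip
By \cite[Thm.~A]{AB}, the ball $T'=\sd^2T$ is shellable. Let $\Delta$ be the union of $T'$ with a cone over $\partial T'$. This is a subdivision of $\partial\sigma^4$, so it is star-shaped. It is also shellable: shell $T'$ first, and then the cone over the $2$-sphere $\partial T'$. It has at most $r^C$ facets.

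If $\sd^k\Delta$ is polytopal, then Lemma \ref{lem:link} applies to its Schlegel diagram with $\lambda=12\cdot2^k$. Together with (D1), this gives
\[cr^{1/3}\le\herdisc\Lambda\le C4^kr^{1/4}(\log r)^{9/2}.\]
Hence $k\ge c\log r$ for large $r$, which settles $d=3$.

For $d>3$, take iterated suspensions, which remain star-shaped and shellable. Suspension does not decrease $k$. Indeed, the link of an original vertex in $\sd^k\Delta$ is the $k$-th derived subdivision of its link in $\Delta$, and vertex links of polytopal spheres are polytopal.
\end{proof}

\subsection{Regular triangulations and bistellar moves}
It is also proved in \cite{AI} that every triangulation of a convex polytope has a regular iterated derived subdivision. Our arguments determine how many rounds this takes.

\begin{thm}\label{thm:reg}
Every triangulation $T$ of a convex $d$-polytope with $n\ge2$ simplices of dimension $d$ has a regular derived subdivision $\sd^kT$ with $k\le C\log n$. For every $d\ge3$, this is optimal up to the constant.
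\end{thm}
\begin{proof}
For the upper bound, repeat Claim 2 in the proof of Theorem \ref{thm:main}(a), with affine functions in place of linear forms. For the lower bound with $d=3$, take the triangulation $T'$ above, and apply Lemma \ref{lem:link} directly to a regular $\sd^kT'$. For $d>3$, take iterated pyramids over $T'$; regularity passes to faces of the polytope.
\end{proof}

Finally, we improve Mijatovi\'c's bound of $2^{O(n^2)}$ bistellar moves \cite{Mij}.

\begin{cor}\label{cor:pachner}
Every simplicial $3$-sphere with $n$ tetrahedra can be transformed into $\partial\sigma^4$ by at most $2^{Cn}$ Pachner (bistellar) moves.
\end{cor}
\begin{proof}
A stellar subdivision at a face contained in $\ell$ tetrahedra is a sequence of $\ell$ moves. It consists of a $1$--$4$ move, followed by $2$--$3$ moves and, in the case of an edge, a final $3$--$2$ move. By Theorem \ref{thm:main}(b), at most $2^{Cn}$ moves therefore lead to the boundary of a simplicial polytope with at most $2^{Cn}$ facets.

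Triangulate this polytope by coning from one of its vertices. This triangulation is regular, hence shellable. Each shelling step changes the boundary by one move.
\end{proof}

We do not know whether Corollary \ref{cor:pachner} is optimal, or whether the logarithm in Theorem \ref{thm:reg} is needed for $d=2$. For arbitrary PL $4$-spheres, Theorem \ref{thm:main}(a) reduces the growth of $k(\Delta)$ to that of $N(\Delta)$. A computable bound on either would solve the recognition problem for the PL $4$-sphere, which is open.

\end{document}
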